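# On the Number of Linear Solves Needed for Bound-Constrained Problems with M-Matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study quadratic programs and complementarity problems whose matrix is an M-matrix. This class contains discrete obstacle problems, optimal stopping, and flow diffusion. The best bounds known to us on the number of linear systems needed for a high-accuracy solution are $\tilde O(n^{1/3})$ in the symmetric case and $\tilde O(n^{1/2})$ in general. We prove that $O(\log\kappa\cdot\log(\kappa/\epsilon))$ systems suffice in every dimension, where $\kappa$ is a condition number. The result extends to H-matrices and to arbitrary separable monotone nonlinearities. The proof shows that a noisy Newton step contracts, with absolute constants, in a scaled neighborhood of a smoothing path. We obtain nearly linear running time for nonsymmetric diagonally dominant problems, and nearly linear work with polylogarithmic depth for symmetric ones. For optimal stopping with terminal rewards, we remove the condition number altogether.

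## 1 Introduction

Diagonally dominant linear systems can be solved in nearly linear time, and in the symmetric case also in polylogarithmic parallel depth. Much less is known once the variables must be nonnegative. Active-set and interior-point methods reduce the constrained problem to a sequence of linear systems, but the known bounds on the length of this sequence grow like a power of the dimension. To our knowledge, it has remained open whether this growth can be avoided without paying a power of the condition number.

We show that it can. The model problem is

$$\min_{x\in\mathbb R^n}\ \tfrac12x^TAx-b^Tx\quad\text{s.t.}\quad x\ge0, \tag{1}$$

where $A$ is a symmetric M-matrix, that is, a positive definite matrix with nonpositive off-diagonal entries. We treat the more general inclusion

$$0\in Ax-b+\beta(x),\qquad \beta(x)=\beta_1(x_1)\times\dots\times\beta_n(x_n), \tag{2}$$

where each $\beta_i$ is maximal monotone on $\mathbb R$ and $A$ need not be symmetric. If every $\beta_i$ is the normal cone of $[0,\infty)$, then (2) is a linear complementarity problem (LCP), and for symmetric $A$ it is the optimality condition of (1). Other choices give two-sided bounds, $\ell_1$ penalties, or any separable convex term. The choice $\beta_i(s)=-1/s$ on $s>0$, with $b=0$, gives diagonal scaling of a symmetric $A$ to unit row and column sums.

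We assume that the diagonal part $D$ of $A$ is positive and that, for $P_A=I-D^{-1}A$, the entrywise absolute value $|P_A|$ has spectral radius below one. Such an $A$ is called an *H-matrix with positive diagonal*. Every nonsingular M-matrix is one. Our condition number is

$$\kappa(A)=\max\{2,\ \|(I-|P_A|)^{-1}\|_\infty\}.$$

For an M-matrix, the norm on the right equals $\|A^{-1}D\|_\infty$.

Instances of (2) arise from obstacle problems and optimal stopping [2, 11], from the clearing of financial networks [17], and from graph clustering by flow diffusion [18].

### 1.1 Contributions

Our main result, Theorem 4.3, reduces the error in (2) by a factor $\epsilon$ with

$$O\big(\log\kappa(A)\cdot\log(\kappa(A)/\epsilon)\big)$$

inexact linear solves. Apart from one preprocessing solve, each system has the matrix $A$ plus a nonnegative diagonal. The nonlinearity is accessed only through its one-dimensional resolvents. For (1) and for M-matrix scaling, this replaces the $\tilde O(n^{1/3})$ bound of Vladu [25] by a polylogarithmic one.

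Combined with known linear solvers, the theorem gives nearly linear time for nonsymmetric diagonally dominant problems. For $\ell_2$ flow diffusion on a graph with $m$ edges, it gives work $\tilde O(m)$ and depth $\tilde O(1)$, where [25] obtains work $\tilde O(mn^{1/3})$ and depth $\tilde O(n^{1/3})$.

We also show that optimal stopping with terminal rewards needs only $O(\log^2(n/\epsilon))$ solves and the diagonal of one inverse, however small the transition probabilities are. Approximating its value to inverse quasipolynomial accuracy is therefore in $\mathsf{NC}$. At exponentially small accuracy the problem is $\mathsf P$-hard.

The approach comes from Dezfulian and Wächter [14], who study a barrier method for bound-constrained problems with noisy evaluations. Building on [21], they prove a recurrence

$$e^+\le M_2e^2+M_1\epsilon_He+M_0\epsilon_g \tag{3}$$

for the error $e$ before and $e^+$ after a noisy Newton step. Their key idea is to measure the error in a norm scaled along the central path. The constants then do not depend on the barrier parameter, and the iterates stay confined near the path in spite of persistent noise. Their constants depend on the instance, and they do not consider complexity.

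We choose the path and the scaled norms so that the constants in (3) are absolute along the entire path, with no nondegeneracy assumption. We then prove that this path has speed at most $\lceil\log\kappa\rceil$. The tolerance to noise lets us evaluate the smoothed functions by a coarse quadrature and solve the linear systems inexactly.

### 1.2 Literature Review

For an LCP with an M-matrix, the method of Chandrasekaran [4] and the related active-set and policy-iteration methods [2, 20] terminate after $O(n)$ solves. Projected Jacobi iteration needs no solves, but its iteration bound is proportional to $\kappa(A)$. The LCP can also be written as a linear program [11], which interior-point methods solve in $\tilde O(\sqrt n)$ steps; see [22]. The closest earlier result is that of Vladu [25], who shows that a log-barrier method with adaptive steps needs only $\tilde O(n^{1/3})$ iterations when the M-matrix is symmetric.

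For graph Laplacians, fast sequential algorithms are known. Chen, Peng, and Wang [7] solve $\ell_2$ flow diffusion in nearly linear time with a recursive combinatorial preconditioner. The algorithm of [6] handles a broad class of convex flow problems in almost linear time. Neither is a reduction to few linear systems, and neither gives polylogarithmic depth or covers nonsymmetric $A$.

Smoothing complementarity conditions by convolution is due to Chen and Mangasarian [5], and for an LCP our smoothing belongs to their family. Burke and Xu [3] bound the iteration count of a smoothing method by a polynomial in a condition measure. A polynomial bound for a smoothing method on symmetric cone programs appears in [13]. Entropy smoothing of optimal stopping is studied in [15].

Multiplicative stability of second derivatives is the quasi-self-concordance of Bach [1]. Cohen, Mądry, Tsipras, and Vladu [10] use it in the $\ell_\infty$ norm for matrix scaling. Their Newton steps approximately solve box-constrained quadratic programs, whereas ours are linear systems.

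Finally, solving general Markov decision processes is $\mathsf P$-complete [23].

### 1.3 Notation

Unmarked norms are the $\ell_\infty$ norm and its induced matrix norm. Absolute values, maxima, and inequalities of vectors and matrices are entrywise, and $y_+=\max\{y,0\}$. The all-ones vector is $\mathbf e$. A capital letter denotes the diagonal matrix of the corresponding vector, so $V=\operatorname{diag}(v)$ and $\Sigma=\operatorname{diag}(\sigma)$. Logarithms are natural. The notation $\tilde O$ hides powers of logarithms of the dimension, the conditioning, and $1/\epsilon$. Work and depth count arithmetic operations, except in statements about complexity classes.

### 1.4 Organization

Section 2 states the method. Section 3 bounds the speed of the smoothing path. Section 4 analyzes the noisy Newton step and proves the main theorem. Section 5 derives the consequences for sequential and parallel complexity, and Section 6 concludes.

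## 2 A path-following method with noisy evaluations

### 2.1 Fixed-point form and smoothing

We work with the equation

$$t=PJ(t)+q,\qquad J(t)=(J_1(t_1),\dots,J_n(t_n)). \tag{4}$$

**Assumption 2.1.** Each $J_i:\mathbb R\to\mathbb R$ is nondecreasing and $1$-Lipschitz, and $\|P\|\le1-1/\kappa$ for some $\kappa\ge2$.

Under this assumption the right-hand side of (4) is a contraction, so there is a unique solution $t_*$. We set $\ell=\lceil\log\kappa\rceil\ge1$.

To bring (2) into this form, let $\hat J_i=(\mathrm{id}+\beta_i/A_{ii})^{-1}$. By maximal monotonicity, this resolvent is defined on $\mathbb R$, nondecreasing, and $1$-Lipschitz. For an LCP it is $\max\{0,\cdot\}$. A vector $x$ solves (2) if and only if $x=\hat J(\hat t)$, where

$$\hat t=P_A\hat J(\hat t)+D^{-1}b. \tag{5}$$

A diagonal scaling now gives Assumption 2.1.

**Lemma 2.2.** *Let $|\hat P|$ have spectral radius below one, let each $\hat J_i$ be nondecreasing and $1$-Lipschitz, and let $v$ satisfy $\mathbf e\le(I-|\hat P|)v\le2\mathbf e$. Then*

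$$\mathbf e\le v\le2\|(I-|\hat P|)^{-1}\|\,\mathbf e.$$

*The substitution $\hat t=Vt$ turns $\hat t=\hat P\hat J(\hat t)+\hat q$ into (4), with*

$$P=V^{-1}\hat PV,\qquad J(t)=V^{-1}\hat J(Vt),\qquad q=V^{-1}\hat q,$$

*and Assumption 2.1 holds with $\kappa=\max\{2,\|v\|\}$.*

*Proof.* The bounds on $v$ follow from $(I-|\hat P|)^{-1}=\sum_{j\ge0}|\hat P|^j\ge I$. The scaling preserves monotonicity and the Lipschitz constant of each component of $\hat J$. Finally,

$$|P|\mathbf e=V^{-1}|\hat P|v\le V^{-1}(v-\mathbf e)\le(1-1/\kappa)\mathbf e.\qquad\square$$

One inexact solve with right-hand side $\frac32\mathbf e$ provides $v$, so $\kappa$ need not be known in advance.

Let $\xi$ be a random variable with the Laplace density $\rho(\xi)=\frac12\exp(-|\xi|)$. For $a\ge0$ it satisfies

$$\mathbb P(|\xi|>a)=\mathbb E(|\xi|-a)_+=\exp(-a). \tag{6}$$

For $\mu>0$ define

$$J_i^\mu(s)=\mathbb E\,J_i(s+\mu\xi),\qquad \sigma_i^\mu(s)=1-(J_i^\mu)'(s).$$

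Since $0\le J_i'\le1$ almost everywhere, we have

$$\sigma_i^\mu(s)=\int(1-J_i'(y))\,\rho\Big(\frac{y-s}{\mu}\Big)\frac{dy}{\mu}\in[0,1]. \tag{7}$$

Thus $J^\mu$ also satisfies Assumption 2.1, and

$$F^\mu(t):=t-PJ^\mu(t)-q$$

has a unique zero $t_*^\mu$. We call $\mu\mapsto t_*^\mu$ the *smoothing path* and set $t_*^0=t_*$. The Jacobian of $F^\mu$ at $t$ is $G(\sigma^\mu(t))$, where

$$G(\sigma)=I-P(I-\Sigma).$$

### 2.2 The algorithm

The method takes one inexact Newton step for each value of $\mu$.

> **Algorithm 1.** Noisy path following for (4).
>
> **Require:** a point $t_0$ and a number $R>0$ with $\|t_0-t_*\|\le R$.
>
> 1. Replace each $J_i(s)$ by $J_i(\min\{\max\{s,t_{0,i}-R\},t_{0,i}+R\})$. Set $\mu_0=6R$.
> 2. For $k=0,1,\dots$:
>    - Compute estimates $\tilde J_k$ of $J^{\mu_k}(t_k)$ and $\tilde\sigma_k\in[0,\frac{24}{25}]^n$ of $\sigma^{\mu_k}(t_k)$.
>    - Set $\Lambda_k=\tilde\Sigma_k(I-\tilde\Sigma_k)^{-1}$ and compute $w_k$ with
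>    $$(I-P+\Lambda_k)w_k=P\tilde J_k+q-t_k+r_k,$$
>    where $r_k$ is the residual of the linear solver.
>    - Set $t_{k+1}=t_k+(I+\Lambda_k)w_k$ and $\mu_{k+1}=(1-\frac1{8\ell})\mu_k$.

Step 1 preserves Assumption 2.1 and does not change $t_*$ or $J(t_*)$. In statements about the algorithm, $J$ and the smoothing path refer to this truncated map.

Note that $0\le\Lambda_k\le24I$. Since $(I-\tilde\Sigma_k)(I+\Lambda_k)=I$, the step satisfies

$$G(\tilde\sigma_k)(t_{k+1}-t_k)=P\tilde J_k+q-t_k+r_k. \tag{8}$$

We measure evaluation errors in the scaled norm

$$\|y\|_\sigma=\max_i\frac{|y_i|}{\sigma_i+1/\kappa}.$$

**Assumption 2.3.** There are constants $\epsilon_H\le\frac1{10}$, $\epsilon_J\le\frac1{20}$, and $\epsilon_L\le\frac1{30}$ such that, for all $k$,

$$\|\tilde\sigma_k-\sigma^{\mu_k}(t_k)\|_{\tilde\sigma_k}\le\epsilon_H,\qquad \|\tilde J_k-J^{\mu_k}(t_k)\|_{\tilde\sigma_k}\le\epsilon_J\mu_k,\qquad \|r_k\|\le\frac{\epsilon_L\mu_k}{\kappa}.$$

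The scaled noise levels do not have to diminish. This is why a coarse quadrature is enough, even if the $J_i$ are nonsmooth and are available only as black boxes.

**Lemma 2.4.** *Under Assumption 2.1, estimates satisfying the first two conditions of Assumption 2.3, with $\epsilon_H=0.085$ and $\epsilon_J=\frac1{24}$, can be computed from $O(\log\kappa)$ values of each $J_i$.*

*Proof.* Fix $i$ and $k$, write $s=t_{k,i}$, and drop both indices. Let $h=\frac1{25}$ and $N=\lceil25\log(25\kappa)\rceil$, so that $\exp(-Nh)\le1/(25\kappa)$. Let $\hat\xi$ be obtained by rounding $\xi$ toward zero onto the grid $\{jh:|j|\le N\}$. For $-N\le j<N$, define

$$\omega_j=\mathbb P\big(jh\le\xi\le(j+1)h\big),\qquad c_j=1-\frac{J(s+\mu(j+1)h)-J(s+\mu jh)}{\mu h}\in[0,1].$$

Set

$$\tilde J=\mathbb E\,J(s+\mu\hat\xi),\qquad c=\sum_j\omega_jc_j,\qquad\tilde\sigma=(1-h)c\in[0,\tfrac{24}{25}].$$

These are finite sums that use $2N+1$ values of $J$.

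The function $Q(y)=y-J(y)$ is nondecreasing and $1$-Lipschitz. As $\xi$ crosses the $j$th cell, $Q(s+\mu\xi)$ increases by $\mu hc_j$. Using $\mathbb E\xi=\mathbb E\hat\xi=0$ and (6), we get

$$|\tilde J-J^\mu(s)|\le\mathbb E\,|Q(s+\mu\xi)-Q(s+\mu\hat\xi)|\le\mu hc+\mu\exp(-Nh)\le\frac{\mu}{24}\Big(\tilde\sigma+\frac1\kappa\Big).$$

On the $j$th cell, $\rho$ lies between $\exp(-h)\omega_j/h$ and $\exp(h)\omega_j/h$, and the average of $1-J'(s+\mu\xi)$ is $c_j$. Hence this cell contributes between $\exp(-h)\omega_jc_j$ and $\exp(h)\omega_jc_j$ to (7). The two tails together contribute at most $\exp(-Nh)$. Therefore

$$|\tilde\sigma-\sigma^\mu(s)|\le(\exp(h)-1+h)c+\frac1{25\kappa}\le0.085\Big(\tilde\sigma+\frac1\kappa\Big).\qquad\square$$

## 3 Global behavior of the smoothing path

Assumption 2.1 holds throughout this section. The contraction property alone gives $\|t_*^\mu-t_*\|\le\kappa\mu$, because $|J_i^\mu-J_i|\le\mu$. We now replace $\kappa$ by its logarithm. The first lemma collects two properties of the Laplace kernel.

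**Lemma 3.1.** *For all $i$, all $\mu>0$, and all $s,s'\in\mathbb R$,*

$$\sigma_i^\mu(s')\le\exp(|s'-s|/\mu)\,\sigma_i^\mu(s), \tag{9}$$

$$|\partial_\mu J_i^\mu(s)|\le\ell\,\big(\sigma_i^\mu(s)+1/\kappa\big). \tag{10}$$

*Moreover, $J_i^\mu(s)$ is continuously differentiable in $(s,\mu)$.*

*Proof.* Inequality (9) follows from (7) and $\rho(a')\le\exp(|a'-a|)\rho(a)$. By dominated convergence and $\mathbb E\xi=0$,

$$\partial_\mu J_i^\mu(s)=\mathbb E[\xi J_i'(s+\mu\xi)]=-\mathbb E[\xi\,(1-J_i'(s+\mu\xi))].$$

Now use $|\xi|\le\ell+(|\xi|-\ell)_+$, the bounds $0\le1-J_i'\le1$, and (6). They give

$$|\partial_\mu J_i^\mu(s)|\le\ell\sigma_i^\mu(s)+\exp(-\ell),$$

which implies (10). After the substitution $y=s+\mu\xi$, both partial derivatives are integrals of a bounded function of $y$ against kernels that depend continuously on $(s,\mu)$ in $L^1$. Hence they are continuous. $\square$

The inverse Jacobian can have norm as large as $\kappa$. The next lemma shows that this factor disappears in the scaled norm.

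**Lemma 3.2.** *For every $\sigma\in[0,1]^n$, the matrix $G(\sigma)$ is nonsingular, $\|G(\sigma)^{-1}\|\le\kappa$, and*

$$\|G(\sigma)^{-1}Py\|\le\|y\|_\sigma\qquad\text{for all }y\in\mathbb R^n.$$

*Proof.* The matrix $B=|P|(I-\Sigma)$ is nonnegative and has norm at most $1-1/\kappa$. The Neumann series gives the first two claims, as well as $|G(\sigma)^{-1}|\le(I-B)^{-1}$.

Let $\|y\|_\sigma\le1$. Since $|P|\mathbf e\le(1-1/\kappa)\mathbf e$,

$$|Py|\le|P|\sigma+\frac{\mathbf e}{\kappa}\le|P|\sigma+\mathbf e-|P|\mathbf e=(I-B)\mathbf e.$$

Multiplying by the nonnegative matrix $(I-B)^{-1}$ yields $|G(\sigma)^{-1}Py|\le\mathbf e$. $\square$

**Theorem 3.3.** *For all $\mu,\mu'\ge0$,*

$$\|t_*^\mu-t_*^{\mu'}\|\le\ell\,|\mu-\mu'|.$$

*Proof.* By the implicit function theorem, the path is continuously differentiable for $\mu>0$. With $\sigma=\sigma^\mu(t_*^\mu)$,

$$\frac{dt_*^\mu}{d\mu}=G(\sigma)^{-1}P\,(\partial_\mu J^\mu)(t_*^\mu).$$

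By (10), $\|(\partial_\mu J^\mu)(t_*^\mu)\|_\sigma\le\ell$. Lemma 3.2 therefore bounds the norm of the derivative by $\ell$. The path is continuous at zero because $\|t_*^\mu-t_*\|\le\kappa\mu$. Integration completes the proof. $\square$

**Remark 3.4.** For $P\ge0$, think of a random walk with transition matrix $P$ that stops at state $i$ with probability $\sigma_i$. The walk may take about $\kappa$ steps, and smoothing errors could accumulate over all of them. Inequality (10) charges the error at each step to the probability of stopping there. Lemma 3.2 expresses the fact that the walk stops at most once.

## 4 Local convergence

We now analyze Algorithm 1 under Assumptions 2.1 and 2.3. The scaled errors before and after a step are

$$e_k=\frac{\|t_k-t_*^{\mu_k}\|}{\mu_k},\qquad e_k^+=\frac{\|t_{k+1}-t_*^{\mu_k}\|}{\mu_k}.$$

### 4.1 A noisy contraction with absolute constants

**Theorem 4.1.** *For every $k$,*

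$$e_k^+\le(1+\epsilon_H)\big(\exp(e_k)-1-e_k\big)+\epsilon_He_k+\epsilon_J+\epsilon_L. \tag{11}$$

*Proof.* Drop the index $k$ from $\mu_k$, $\tilde\sigma_k$, and $\tilde J_k$. Let $\delta=t_k-t_*^\mu$ and $\sigma=\sigma^\mu(t_k)$, and define

$$\bar\sigma_i=\int_0^1\sigma_i^\mu(t_{k,i}-a\delta_i)\,da.$$

Since $F^\mu(t_*^\mu)=0$, we have $F^\mu(t_k)=G(\bar\sigma)\delta$. Also $G(\tilde\sigma)-G(\bar\sigma)=P(\tilde\Sigma-\bar\Sigma)$. Hence (8) gives

$$G(\tilde\sigma)(t_{k+1}-t_*^\mu)=P\Big[(\Sigma-\bar\Sigma)\delta+(\tilde\Sigma-\Sigma)\delta+\big(\tilde J-J^\mu(t_k)\big)\Big]+r_k. \tag{12}$$

We bound the three terms in brackets. Applying (9) in both directions, and using $|\delta_i|\le\mu e_k$, we obtain

$$|\sigma_i-\bar\sigma_i|\,|\delta_i|\le\mu e_k\,\sigma_i\int_0^1(\exp(ae_k)-1)\,da=\mu\sigma_i\big(\exp(e_k)-1-e_k\big).$$

Assumption 2.3 gives $\sigma_i\le(1+\epsilon_H)(\tilde\sigma_i+1/\kappa)$. Thus

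$$\|(\Sigma-\bar\Sigma)\delta\|_{\tilde\sigma}\le\mu(1+\epsilon_H)\big(\exp(e_k)-1-e_k\big).$$

By the same assumption, the other two terms have $\|\cdot\|_{\tilde\sigma}$-norm at most $\mu\epsilon_He_k$ and $\mu\epsilon_J$.

Now multiply (12) by $G(\tilde\sigma)^{-1}$ and apply Lemma 3.2. The residual contributes at most $\kappa\|r_k\|\le\mu\epsilon_L$. Dividing by $\mu$ proves (11). $\square$

For $e_k\le1$, inequality (11) implies (3) with $M_2=1.1$, $M_1=M_0=1$, and $\epsilon_g=\epsilon_J+\epsilon_L$.

### 4.2 Confinement to a neighborhood of the path

**Theorem 4.2.** *The iterates of Algorithm 1 satisfy $e_k\le\frac12$ for all $k$. Consequently,*

$$\|t_k-t_*\|\le(\ell+\tfrac12)\mu_k\le9\ell R\exp\Big(-\frac{k}{8\ell}\Big). \tag{13}$$

*Proof.* After Step 1, the range of $J_i$ is an interval of length at most $2R$, and this interval also contains the values of $J_i^\mu$. Therefore

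$$\|t_*^{\mu_0}-t_*\|=\|P(J^{\mu_0}(t_*^{\mu_0})-J(t_*))\|\le2R.$$

It follows that $e_0\le3R/\mu_0=\frac12$.

Suppose that $e_k\le\frac12$. Theorem 4.1 gives

$$e_k^+\le1.1\big(\exp(\tfrac12)-\tfrac32\big)+\tfrac1{20}+\tfrac1{20}+\tfrac1{30}<0.3.$$

By Theorem 3.3, $\|t_*^{\mu_k}-t_*^{\mu_{k+1}}\|\le\mu_k/8$. Since $\mu_{k+1}\ge\frac78\mu_k$,

$$e_{k+1}\le\tfrac87\big(0.3+\tfrac18\big)<\tfrac12.$$

This proves the first claim. Inequality (13) follows from it and from Theorem 3.3 with $\mu'=0$. $\square$

Returning to the original problem gives the main result.

**Theorem 4.3.** *Let $A$ be an H-matrix with positive diagonal, let $x_*$ be the unique solution of (2), and let $x_0\in\mathbb R^n$ and $\epsilon\in(0,1)$. A point $x$ in the domain of $\beta$ with*

$$\|x-x_*\|\le\epsilon\,\|x_0-x_*\|$$

*can be computed with one solve with $I-|P_A|$, followed by*

$$O\big(\log\kappa(A)\cdot\log(\kappa(A)/\epsilon)\big)$$

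*iterations. Each iteration uses one product with $A$, $O(\log\kappa(A))$ evaluations of each resolvent, and one solve with $D^{-1}A+\Lambda$, where $\Lambda$ is diagonal and $0\le\Lambda\le24I$. A relative residual of $1/(240\,\kappa(A)^2)$ suffices in every solve.*

*Proof.* Apply Lemma 2.2 to (5), so that $\kappa\le2\kappa(A)$ and $x_*=VJ(t_*)$. Set

$$t_0=V^{-1}(P_Ax_0+D^{-1}b),\qquad R=\kappa\,\|t_0-PJ(t_0)-q\|.$$

Then $t_0-t_*=PV^{-1}(x_0-x_*)$, so $\|t_0-t_*\|\le\|x_0-x_*\|$. The contraction property gives

$$\|t_0-t_*\|\le R\le2\kappa\|t_0-t_*\|.$$

If $R=0$, return $VJ(t_0)=x_*$. Otherwise run Algorithm 1, with the estimates of Lemma 2.4, for

$$k=\lceil8\ell\log(18\kappa^2\ell/\epsilon)\rceil$$

iterations, and return $x=VJ(t_k)$. Each $x_i$ is a value of the $i$th resolvent, so it lies in the domain of $\beta_i$. By (13),

$$\|x-x_*\|\le\kappa\|t_k-t_*\|\le\epsilon\|x_0-x_*\|.$$

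It remains to check the accuracy of the solves, which we do along the induction in Theorem 4.2. If $e_j\le\frac12$, then

$$\|P\tilde J_j+q-t_j\|\le\|F^{\mu_j}(t_j)\|+\|\tilde J_j-J^{\mu_j}(t_j)\|\le2\mu_j.$$

A relative residual of $1/(60\kappa)$ therefore gives $\epsilon_L\le\frac1{30}$. Finally,

$$I-P+\Lambda_j=V^{-1}(D^{-1}A+\Lambda_j)V,$$

and the scaling by $V$ changes relative residuals by a factor of at most $\kappa$. $\square$

**Remark 4.4 (Stopping test and active sets).** The bound $(\ell+\frac12)\mu_k$ in (13) contains no unknown quantity. For an LCP with slack $z_*=Ax_*-b$, we have $Vt_*=x_*-D^{-1}z_*$. Hence $t_{k,i}<-(\ell+\frac12)\mu_k$ certifies that the $i$th bound is active, and $t_{k,i}>(\ell+\frac12)\mu_k$ certifies that it is inactive. Under strict complementarity, all indices are certified once $(2\ell+1)\mu_k<\min_i|t_{*,i}|$. One exact solve then gives $x_*$.

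**Remark 4.5 (Obstacle problems).** For the five-point Dirichlet Laplacian on the unit square with mesh width $h$, one has $\kappa(A)=O(h^{-2})$. Theorem 4.3 gives $O(\log(1/h)\log(1/(h\epsilon)))$ solves, for one or two obstacles. No regularity of the obstacles or of the contact set is needed.

### 4.3 Two illustrative examples

The constant in Theorem 3.3 is asymptotically sharp. Take $n=1$, $P=1-1/\kappa$, $q=0$, and $J(s)=s_+$. Then $J^\mu(s)=s_++\frac\mu2\exp(-|s|/\mu)$. The path is $t_*^\mu=a\mu$, where $a\exp(a)=(\kappa-1)/2$. Its speed $a$ is $(1-o(1))\log\kappa$ as $\kappa\to\infty$.

The second example explains why we do not use the logarithmic barrier. Its central path is defined by $x>0$ and $x_i(Ax-b)_i=\mu$ for all $i$. Its curvature term $\mu X^{-2}$ is stable only while the coordinates change by bounded factors.

**Proposition 4.6.** *There are arbitrarily large instances of (1) with $\kappa(A)=2$ and the following property. Let a decreasing sequence of barrier parameters run from $18$ to $2$, and suppose that consecutive central points differ by a factor less than two in every coordinate. Then the sequence has at least $(n/145)^{1/3}$ terms.*

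*Proof.* For an integer $M\ge1$, let $N=144M^2$. Take $M$ disjoint stars with $N$ leaves each, so that $n\le145M^3$. The matrix $A$ has diagonal entries $2N$ at centers and $2$ at leaves, and entry $-1$ on each edge. Thus $\kappa(A)=2$. Let $b$ vanish at the leaves and equal $-N\theta_j$ at the $j$th center, where $\theta_j=1+j/M$ for $j=1,\dots,M$.

At a central point, all leaves of star $j$ have the same value $y$, by uniqueness. If $u$ is the value at the center, then

$$y(2y-u)=\mu,\qquad u(2u-y+\theta_j)=\mu/N.$$

Put $a=\sqrt{\mu/2}$. The first equation gives $a\le y\le a+u/2$.

If $a\ge\theta_j+8/\sqrt N$, the second equation gives $2u>y-\theta_j$, so $u>4/\sqrt N$. If $a\le\theta_j-4/\sqrt N$, then $2u-y+\theta_j\ge4/\sqrt N$ and $\mu\le8$, so $u\le2/\sqrt N$.

Some term of the sequence must therefore have $a\in(\theta_j-4/\sqrt N,\ \theta_j+8/\sqrt N)$. These $M$ intervals are disjoint and lie in $(1,3)$, which proves the claim. $\square$

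## 5 Consequences for sequential and parallel complexity

### 5.1 Diagonally dominant problems

We use the following known results on linear systems.

**Theorem 5.1 ([8, 9, 24]).** *Let $B$ be a nonsingular row diagonally dominant matrix with positive diagonal, $m$ nonzero entries, and $\|B\|\|B^{-1}\|\le U$. Given $y$ and $\delta\in(0,\frac12)$, a vector $w$ with $\|Bw-y\|\le\delta\|y\|$ can be computed, with high probability, in work $m\operatorname{polylog}(nU/\delta)$. If $B$ is symmetric, this can be done in depth $\operatorname{polylog}(nU/\delta)$ with the same form of work bound.*

Residuals can be checked, so a failed solve can be detected and repeated.

**Corollary 5.2.** *In Theorem 4.3, let $A$ be row diagonally dominant with $m$ nonzero entries. Let $U$ bound both $\kappa(A)$ and $\max_iA_{ii}/\min_iA_{ii}$, and count each resolvent evaluation as one operation. Then $x$ can be computed, with high probability, in work $m\operatorname{polylog}(nU/\epsilon)$. If $A$ is symmetric, the depth is $\operatorname{polylog}(nU/\epsilon)$.*

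*Proof.* After multiplication by $D$, the systems have the matrices $D(I-|P_A|)$ and $A+D\Lambda$. These are row diagonally dominant, and they are symmetric if $A$ is. The Neumann series gives

$$|(I+\Lambda-P_A)^{-1}|\le(I-|P_A|)^{-1}.$$

Since $\Lambda\le24I$, all condition numbers are at most $26U^2$. The required relative residuals are inverse polynomials in $U$. Theorem 5.1 applies to each solve. All other operations are matrix-vector products, norms, or coordinatewise computations. $\square$

The $\ell_2$ flow diffusion problem is (1) with a graph Laplacian, which is singular. A small regularization brings it into our setting.

**Corollary 5.3.** *Let $L$ be the Laplacian of a connected graph with $n\ge2$ vertices, $m$ edges, and weights in $[1,U]$. Let $\mathbf e^Tb\le0$ and $f(x)=\frac12x^TLx-b^Tx$. For $\epsilon\in(0,1)$, a point $x\ge0$ with*

$$f(x)\le\min_{y\ge0}f(y)+\epsilon\|b\|^2$$

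*can be computed, with high probability, in work $m\operatorname{polylog}(nU/\epsilon)$ and depth $\operatorname{polylog}(nU/\epsilon)$.*

*Proof.* We may assume that $\|b\|=1$. Subtracting $(\min_ix_i)\mathbf e$ from a feasible $x$ does not increase $f$. If $x$ has a zero coordinate, the Cauchy–Schwarz inequality along a path gives $x^TLx\ge\|x\|^2/n$. Thus a minimizer $\bar x$ with a zero coordinate exists, and $f(\bar x)\le0$ implies $\|\bar x\|\le2n^2$.

Let $\delta=\epsilon/(4n^5)$ and $f_\delta(x)=f(x)+\frac\delta2\|x\|_2^2$. Then $f\le f_\delta$ and $f_\delta(\bar x)\le f(\bar x)+\epsilon/2$.

The matrix $A=L+\delta I$ has $\kappa(A)\le(nU+\delta)/\delta$. The constrained minimizer of $f_\delta$ has Euclidean norm at most $2\sqrt n/\delta$, because its objective value is nonpositive. Within unit distance of this minimizer, the gradient of $f_\delta$ is bounded by a polynomial in $nU/\epsilon$. Corollary 5.2, with $x_0=0$ and inverse polynomial accuracy, therefore minimizes $f_\delta$ to within $\epsilon/2$. $\square$

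### 5.2 Optimal stopping without a condition number

Let $T\ge0$ satisfy $T\mathbf e\le\mathbf e$ and have spectral radius below one. It describes a Markov chain that eventually terminates with reward zero unless it is stopped earlier. If stopping at state $i$ pays $g_i\in[0,1]$, the optimal value $u_*\in[0,1]^n$ is the unique solution of

$$u=\max\{g,Tu\}. \tag{14}$$

The expected lifetime of the chain may be exponential in the input length, so Theorem 4.3 does not directly give a polylogarithmic bound. We shorten the lifetime by allowing stops only at random opportunities, a device studied in [16]. The rate of opportunities at a state is chosen inversely proportional to the expected number of visits to that state when the chain starts there.

**Theorem 5.4.** *Let $A=I-T$ and $\epsilon\in(0,\frac12)$. Given the diagonal of $A^{-1}$, a vector within $2\epsilon$ of $u_*$ can be computed with $O(\log^2(n/\epsilon))$ solves with $A$ plus a nonnegative diagonal. If the data are rational and $\log(1/\epsilon)$ is polylogarithmic in the input length, the whole computation is in $\mathsf{NC}$.*

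*Proof.* Let $\Gamma=A^{-1}\ge0$. The entry $\Gamma_{ij}$ is the expected number of visits to $j$ starting from $i$. The strong Markov property gives $\Gamma_{ij}\le\Gamma_{jj}$. Define

$$c_i=\frac1{\epsilon\Gamma_{ii}},\qquad \hat P=(A+C)^{-1}C\ge0.$$

Then $(I-\hat P)^{-1}=I+\Gamma C\ge0$. Hence $\hat P$ has spectral radius below one, and

$$\|(I-\hat P)^{-1}\|\le1+n/\epsilon. \tag{15}$$

Consider $\Phi(t)=\hat P\max\{g,t\}$. This map preserves order, and by Lemma 2.2 it is a contraction in a weighted norm. Let $\hat t$ be its fixed point. We claim that

$$u_*-\epsilon\mathbf e\le\hat t\le u_*. \tag{16}$$

By (14), the vector $z=Au_*$ is nonnegative, and $z_i>0$ implies $u_{*,i}=g_i$. From $u_*\ge g$ and $(A+C)u_*\ge Cu_*$, we get $\Phi(u_*)\le u_*$.

Next, $\Gamma_{ii}z_i\le(\Gamma z)_i=u_{*,i}\le1$, so $z_i\le\epsilon c_i$. Let $y=u_*-\epsilon\mathbf e$. Since $A\mathbf e\ge0$, and since $g_i-y_i=\epsilon$ whenever $z_i>0$,

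$$Ay\le z\le C(g-y)_+.$$

Adding $Cy$ and multiplying by $(A+C)^{-1}\ge0$ gives $y\le\Phi(y)$. Iterating $\Phi$ from $y$ and from $u_*$ proves (16).

Apply Lemma 2.2 with $\hat J_i(s)=\max\{g_i,s\}$, $\hat q=0$, and $v=(I+\Gamma C)\mathbf e$. By (15), $\kappa\le1+n/\epsilon$. By (16), we may run Algorithm 1 with $t_0=0$ and $R=1$. Theorem 4.2 gives $\|Vt_k-\hat t\|\le\epsilon$ after $O(\log^2(n/\epsilon))$ iterations.

A product with $\hat P$ requires one solve with $A+C$. The Newton system requires one more solve of the stated form, because

$$(A+C)(I-\hat P+\Lambda)=\big(A+C\Lambda(I+\Lambda)^{-1}\big)(I+\Lambda).$$

For rational data, matrix inversion is in $\mathsf{NC}$ [12]. During the run, $\kappa$, $1/\mu_k$, the iterates, and the sampled values of $J$ are bounded by polynomials in $n/\epsilon$. The constants of Lemma 2.4 are strictly below the limits in Assumption 2.3, so the quadrature weights and the estimates may be rounded to $O(\log(n/\epsilon))$ bits. We may also round $t_{k+1}$ to this precision, since (8) shows that this changes $r_k$ by at most twice the rounding error. The computation thus consists of polylogarithmically many $\mathsf{NC}$ steps on numbers of polynomial length. $\square$

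### 5.3 The dependence on the accuracy

The restriction on $\epsilon$ in Theorem 5.4 cannot be dropped unless $\mathsf{NC}=\mathsf P$. The proof uses the standard device of carrying each wire of a circuit together with its negation [19].

**Proposition 5.5.** *Approximating the solution of (14) to within $4^{-n}/3$ is $\mathsf P$-hard under $\mathsf{NC}$ reductions, even if $\|T\|\le\frac12$.*

*Proof.* We reduce from the evaluation of NAND circuits. For every wire $a$, introduce variables $a$ and $\bar a$, which are fixed to the correct values at the inputs. For a gate $c=\operatorname{NAND}(a,b)$, introduce one more variable $w$ and impose

$$\bar c=(a+b-1)_+,\qquad w=(a+\bar b-1)_+,\qquad c=(\bar a+w)_+.$$

By induction, each wire variable has its Boolean value, and its barred partner has the opposite value.

In topological order, these equations read $y=(By+d)_+$. Here $B\ge0$ is strictly lower triangular, $\|B\|\le2$, and $\|d\|\le1$. The substitution $x_i=4^{-i}y_i$ gives $x=(Tx+q)_+$ with $T\ge0$, $\|T\|\le\frac12$, and $\|q\|\le\frac14$.

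Let $p=(I-T)^{-1}q$, so that $\|p\|\le\frac12$. Then $u=x-p$ satisfies $u=\max\{-p,Tu\}$. Since $u\ge Tu$, we have $u\ge0$. Thus $u$ solves (14) with $g=(-p)_+$. An approximation of $u$ within $4^{-n}/3$ determines every $y_i$. $\square$

## 6 Concluding remarks

For H-matrices, a separable monotone nonlinearity costs only a polylogarithmic number of linear solves. The argument needs a path along which the noisy Newton recurrence of [14] has absolute constants and whose speed is logarithmic in the condition number. Convolution with the Laplace density provides both. Our upper bounds concern this path and make no claim about the standard logarithmic barrier.

We have not optimized the constants or tested the method numerically. We do not know whether the product $\log\kappa\cdot\log(1/\epsilon)$ can be replaced by a sum, or whether Theorem 5.4 extends to two obstacles.
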